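# The Transfer Theorem without its kernel hypothesis, and the range of the Kernel Unipotent Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Efrat's Transfer Theorem to arbitrary epimorphisms. We then decide when its conclusion holds in its main application, the Kernel $n$-Unipotent Conjecture of Mináč and Tân. For odd $p$, the conjecture holds for all fields if and only if $n\le4$. For every $p$ and every $n\ge5$, it fails for $\mathbb C(x,y)$. It holds for local fields for all $n$, and fails for every global field for large $n$.

## 1. Introduction

Fix a prime $p$. Homomorphisms of profinite groups are continuous. Let $U_n$ be the group of unipotent upper-triangular $n\times n$ matrices over $\mathbb F_p$. For a profinite group $G$, let $G_{(n)}$ be the $p$-Zassenhaus filtration, and let $T_n(G)\supseteq G_{(n)}$ be the intersection of the kernels of all homomorphisms $G\to U_n$. Consider the property
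$$\mathrm{KU}_n:\qquad T_n(G)=G_{(n)}.$$
It depends only on the maximal pro-$p$ quotient $G(p)$.

Throughout, $F$ is a field containing a primitive $p$-th root of unity $\zeta$, and $G_F$ is its absolute Galois group. The *Kernel Unipotent Conjecture* [MT17, MT15] asserts that $G_F$ satisfies $\mathrm{KU}_n$ for all $n$.

### Previous results

Let $m\ge2$. Let $\Omega$ be a nonempty set of central extensions of profinite groups
$$0\to\mathbb Z/m\to U_\omega\to\bar U_\omega\to1,$$
with classes $\alpha_\omega$. As in [Ef21], assume that $\mathbb Z/m$ embeds in $\bar U_\omega$, and that $\bar U_\omega$ embeds in a finite power of $U_\omega$. Let $T(G)\le\bar T(G)$ be the intersections of the kernels of all homomorphisms from $G$ to the groups $U_\omega$ and $\bar U_\omega$, respectively.

Let $\pi:S\to G$ be an epimorphism with kernel $N$. Each $\rho:S\to U_\omega$ induces $\bar\rho:S/\bar T(S)\to\bar U_\omega$. Let $\Pi$ be the set of the resulting classes $\bar\rho^*\alpha_\omega$, and consider
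$$\inf:H^2(S/\bar T(S),\mathbb Z/m)\to H^2\bigl(S/(N\cap\bar T(S)),\mathbb Z/m\bigr).$$

Efrat's **Transfer Theorem** [Ef21] assumes that $m$ is prime and $N\le\bar T(S)$. It states that $\pi T(S)=T(G)$ if and only if $\langle\Pi\cap\ker\inf\rangle=\langle\Pi\rangle\cap\ker\inf$.

For $S$ free and $U_\omega=U_n$, the equality $\pi T(S)=T(G)$ is $\mathrm{KU}_n$. But if $G=G_F$ and $n\ge4$, the hypothesis $N\le\bar T(S)$ forces $G_F(p)$ to be free [Ef21, §12]. The recent theorem of Mináč, Tân and Trà [MTT] allows more general target groups, but keeps this hypothesis.

The principal known cases of the conjecture, surveyed in [MT15, MTT], are:

- $n\le3$, for all fields [MS96, EM17];
- all $n$, for free pro-$p$ groups [Ef14], and for odd rigid fields and Demushkin groups of rank at most $2$ [MT15];
- $n=4$, for Demushkin groups (Mináč and Tân; see [MTT]).

To my knowledge, no field violating the conjecture was known, and no case $n\ge4$ was known for all fields.

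### New results

Let $\Pi_\pi\subseteq\Pi$ consist of the classes $\bar\rho^*\alpha_\omega$ with $\rho(N)=1$.

**Theorem A.** *For every $m\ge2$ and every epimorphism $\pi$, the groups*
$$\frac{T(G)\cap\pi\bar T(S)}{\pi T(S)}\qquad\text{and}\qquad\frac{\langle\Pi\rangle\cap\ker\inf}{\langle\Pi_\pi\rangle}$$
*are Pontryagin dual. Hence $\pi T(S)=T(G)$ if and only if $T(G)\le\pi\bar T(S)$ and $\langle\Pi_\pi\rangle=\langle\Pi\rangle\cap\ker\inf$.*

Theorem A is formal. The main result decides whether these conditions hold for absolute Galois groups, in the range $n\ge4$ that Efrat's theorem cannot reach.

**Theorem B.**

1. *If $p$ is odd, then $G_F$ satisfies $\mathrm{KU}_4$ for every $F$.*
2. *Let $p$ be any prime. Suppose $F$ has a valuation whose residue field $E$ has characteristic $p$ and $[E:E^p]\ge p^2$. Then $G_F$ fails $\mathrm{KU}_n$ for every $n\ge5$. This applies whenever $F$ is finitely generated of transcendence degree at least $2$ over a field of characteristic $0$.*

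Thus the conjecture is decided for every pair $(p,n)$ except $(2,4)$, which I leave open.

Part (1) rests on a theorem about Milnor $K$-theory. Write $V=F^\times/F^{\times p}$ additively, with $(a)$ the class of $a$. For odd $p$ and $u\ne0,1$, put $r(u)=(u)\wedge(1-u)$. Let $R\subseteq\Lambda^2V$ be the span of the $r(u)$, and let $P\subseteq R\otimes V$ be the span of the $r(u)\otimes(u)$.

**Theorem C.** *For odd $p$, the kernel of the multiplication map $\delta:R\otimes V\to\Lambda^3V$ is $P$.*

This is a mod $p$ exactness statement for a version of Goncharov's trilogarithmic complex [Go95]. The corresponding rational cohomology group was identified by Bolbachan [Bo] in characteristic $0$ and by Kupers, Rudenko and Sierra [KRS]. Their results are not used here.

**Theorem D.**

1. *Every Demushkin group satisfies $\mathrm{KU}_n$ for all $n$. Hence the conjecture holds for local fields.*
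2. *If $F$ is infinite and finitely generated, for example a global field, then $G_F$ fails $\mathrm{KU}_n$ for all $n\ge p^3+p^2+p+4$.*

For instance, $G_{\mathbb Q}$ fails $\mathrm{KU}_n$ for $p=2$ and $n\ge18$.

We use freely the Merkurjev–Suslin theorem: the cup product induces an isomorphism $K_2(F)/p\cong H^2(G_F,\mathbb F_p)$.

## 2. Proof of Theorem A

Put $Q=\bar T(S)$ and $N_0=N\cap Q$. For $\rho:S\to U_\omega$, the restriction $\psi_\rho=\rho|_Q$ is an $S$-invariant homomorphism $Q\to\mathbb Z/m$. The kernels of the $\psi_\rho$ intersect in $T(S)$. So $Q/T(S)$ is abelian of exponent dividing $m$, and the $\psi_\rho$ generate its dual.

Every homomorphism $S\to\mathbb Z/m$ kills $Q$. By the five-term sequence, the transgressions
$$H^1(Q)^S\to H^2(S/Q),\qquad H^1(N_0)^S\to H^2(S/N_0)$$
are injective. Up to a universal sign, the first sends $\psi_\rho$ to $\bar\rho^*\alpha_\omega$ [Ef21, §4]. By naturality, $\inf\operatorname{trg}\psi=0$ if and only if $\psi(N_0)=0$.

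Therefore $\langle\Pi\rangle\cap\ker\inf$ is the dual of
$$Q/N_0T(S)\cong\pi Q/\pi T(S).$$
The annihilator of $\langle\Pi_\pi\rangle$ consists of the elements killed by every homomorphism $G\to U_\omega$. It is thus $(T(G)\cap\pi Q)/\pi T(S)$, and Pontryagin duality finishes the proof. ∎

If $N\le Q$, then $T(G)\le\bar T(G)=\pi Q$, and the proof shows that $\Pi_\pi=\Pi\cap\ker\inf$. This recovers Efrat's theorem.

## 3. The graded form of the problem

Put $L_d(G)=G_{(d)}/G_{(d+1)}$. Then $L(G)=\bigoplus_dL_d(G)$ is a graded restricted Lie algebra. For a finitely generated pro-$p$ group, Jennings' theorem embeds it in $\bigoplus_dI^d/I^{d+1}$, where $I$ is the augmentation ideal of $\mathbb F_p[[G]]$. A star denotes the continuous dual.

The *type* of $\rho:G\to U_{d+1}$ is its sequence $(a_1,\dots,a_d)$ of superdiagonal characters. These satisfy $a_i\cup a_{i+1}=0$. The map $\rho$ induces a homomorphism $\rho_*$ of graded restricted Lie algebras from $L(G)$ to the strictly upper-triangular matrices, with
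$$\rho_*(\sigma)=\sum_i\sigma(a_i)\,\mathsf E_{i,i+1}\qquad(\sigma\in L_1).$$

Let $\psi_\rho\in L_d^*$ be the corner entry. The common kernel of the $\psi_\rho$ is $(T_{d+1}(G)\cap G_{(d)})/G_{(d+1)}$. For a free presentation of $G$, this is the first group in Theorem A. Since $T_{d+1}(G)\le T_d(G)$, we obtain:

**Lemma 3.1.** *If $G$ satisfies $\mathrm{KU}_{d+1}$, then the $\psi_\rho$ span $L_d(G)^*$. The converse holds if $G$ satisfies $\mathrm{KU}_d$.*

For $G=G_F$, Kummer theory gives $H^1(G,\mathbb F_p)=V$ and $L_1=\operatorname{Hom}(F^\times,\mathbb F_p)$. Continuous multilinear forms on $L_1$ are identified with elements of tensor powers of $V$. We need two standard families of representations.

**Lemma 3.2.**

(a) *Let $u\in F^\times\setminus F^{\times p}$ and $2\le d\le p$. There is a representation $G_F\to U_{d+1}$ of type $(u,\dots,u,1-u)$. It factors through the Galois closure of $F\bigl(\sqrt[p]{1-\sqrt[p]u}\bigr)$.*

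(b) *For $a\in F^\times$ and $d\ge1$ there is $\kappa_a:G_F\to U_{d+1}$ such that $\kappa_{a*}(\sigma)=\sigma(a)\sum_i\mathsf E_{i,i+1}$ whenever $\sigma(-1)=0$.*

*Proof.* (a) By Shapiro's lemma, the Kummer class of $1-\sqrt[p]u$ gives a cocycle with values in
$$\mathbb F_p[\operatorname{Gal}(F(\sqrt[p]u)/F)]=\mathbb F_p[\epsilon]/\epsilon^p.$$
Its reduction modulo $\epsilon$ is the Kummer character of the norm $1-u$. Take the associated extension of $\mathbb F_p$ by $\mathbb F_p[\epsilon]/\epsilon^d$.

(b) The compatible systems of $p$-power roots of $a$ form a copy of $\mathbb Z_p$. An element $g$ acts on it by $j\mapsto\theta j+k$, where $\theta\equiv1\pmod p$ is the cyclotomic character. On $\mathbb F_p[[\mathbb Z_p]]=\mathbb F_p[[\epsilon]]$ it acts by
$$\epsilon^i\mapsto(1+\epsilon)^k\bigl((1+\epsilon)^\theta-1\bigr)^i=\epsilon^i+\Bigl(k+i\tbinom\theta2\Bigr)\epsilon^{i+1}+\cdots.$$
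Modulo $p$, the functions $k$ and $\binom\theta2$ are the Kummer characters of $a$ and $-1$. Reduce modulo $\epsilon^{d+1}$. ∎

## 4. Failure for $n\ge5$

We prove Theorem B(2). Put $d=n-1\ge4$. We construct a nonzero linear map $\Theta:L_d(G_F)^*\to\Omega^2_E$ that kills every $\psi_\rho$. By Lemma 3.1, this suffices.

**Step 1: a differential symbol.** The units of the valuation, modulo $p$-th powers, form a subspace of $V$. So reduction of units extends to a linear map $s:V\to E^\times/E^{\times p}$. Define
$$\omega:V\otimes V\to\Omega^2_E,\qquad\omega(a\otimes b)=d\log s(a)\wedge d\log s(b).$$

This map kills $(u)\otimes(1-u)$. That is clear if $u$ and $1-u$ are both units. Otherwise one of $u$, $1-u$, $u/(u-1)$ is a unit with residue $1$, and it is again clear.

Hence $a\cup b=0$ implies $\omega(a\otimes b)=0$. Also, $d\log$ is injective on $E^\times/E^{\times p}$. We conclude:

> (∗) If $(a_1,\dots,a_d)$ is the type of a representation, then either some $s(a_i)$ is trivial, or all the forms $d\log s(a_i)$ are proportional over $E$.

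**Step 2: choice of coordinates.** The field $F$ has characteristic $0$. Choose units $x,y$ with $d\bar x\wedge d\bar y\ne0$. Their residues are $p$-independent. So they are algebraically independent over $\mathbb F_p$, and $\mathbb F_p(\bar x,\bar y)^\times/p$ injects into $E^\times/p$. In particular, $y$ is transcendental over $K=\mathbb Q(\zeta,x)$.

Every element of $K^\times$ is a power of $1-\zeta$ times a unit with residue in $\mathbb F_p(\bar x)$. The classes of $\bar y-\bar z$, for $\bar z\in\mathbb F_p[\bar x]$, are linearly independent modulo $\mathbb F_p(\bar x)^\times$. Dividing further by the single class $s(1-\zeta)$ creates at most one relation. After discarding at most one $\bar z$, they are therefore independent modulo $s(K^\times)$.

Choose $z_3\in\mathbb Z[x]$ so that $z_1=z_3+x$, $z_2=z_3+1$ and $z_3$ all avoid the discarded residue. Then there are $\chi_1,\chi_2\in L_1(G_F)$ that factor through $s$, vanish on $K^\times$, and satisfy $\chi_i(y-z_j)=\delta_{ij}$ for $j=1,2,3$.

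**Step 3: the invariant.** For $\sigma,\tau\in L_1(G_F)$ put
$$\lambda(\sigma,\tau)=(-\operatorname{ad}\chi_1)^{d-4}\bigl[[\sigma,\chi_1],[\tau,\chi_2]\bigr]\in L_d(G_F).$$
For $\psi\in L_d(G_F)^*$, the bilinear form $\psi\circ\lambda$ is an element of $V\otimes V$. Set $\Theta(\psi)=\omega(\psi\circ\lambda)$.

Let $\rho$ have type $(a_1,\dots,a_d)$. Expanding the brackets shows that $\psi_\rho\circ\lambda$ is a sum of terms
$$\pm\Bigl(\prod_{k\ne i,j}\chi_{l_k}(a_k)\Bigr)\,a_i\otimes a_j,\qquad i\ne j,\quad l_k\in\{1,2\}.$$
In both cases of (∗), $\omega$ kills each term. So $\Theta(\psi_\rho)=0$.

**Step 4: $\Theta\ne0$.** Consider the maximal pro-$p$ extension of $\bar K(y)$ unramified outside $z_1,z_2,z_3,\infty$. Let $\Gamma$ be its Galois group over $K(y)$. A rational base point gives $\Gamma=\Phi\rtimes G_K$, where $\Phi$ is free pro-$p$ of rank $3$.

The Kummer classes $(y-z_j)$ form a $G_K$-invariant basis of $H^1(\Phi,\mathbb F_p)$. Together with $K^\times/p$ they span $H^1(\Gamma,\mathbb F_p)$. Let $X_1,X_2,X_3$ be the dual basis of $L_1(\Phi)$, so that
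$$L(\Phi)\subseteq\operatorname{gr}\mathbb F_p[[\Phi]]=\mathbb F_p\langle X_1,X_2,X_3\rangle.$$
The natural map $G_F\to\Gamma$ sends $\chi_i$ to $X_i$.

We claim that $L(\Phi)$ embeds as an ideal of $L(\Gamma)$; this is a mod $p$ form of the Falk–Randell lemma. Let $\Gamma$ act on $\mathbb F_p[[\Phi]]$, with $\Phi$ acting by left translation and $G_K$ by conjugation. The action on each $I^j/I^{j+1}$ is trivial. So $\Gamma_{(k)}$ acts trivially modulo $I^k$, and Jennings' theorem gives $\Gamma_{(k)}\cap\Phi=\Phi_{(k)}$. This proves the claim.

For $j=1,2$ put $u_j=(y-z_3)/(z_j-z_3)$. Lemma 3.2(a), applied over $K(y)$, gives a representation of type $(u_j,1-u_j)$. It is unramified outside $z_j,z_3,\infty$, so it factors through $\Gamma$. It sends $X_3$ to $\mathsf E_{12}$, $X_j$ to $\mathsf E_{23}$, and the remaining generator to $0$.

On $L_2(\Phi)$, its corner entry is therefore the coefficient of $X_3X_j$. Hence, for $\sigma\in L_1(\Gamma)$ and $i,j\in\{1,2\}$,
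$$\text{the coefficient of }X_3X_j\text{ in }[\sigma,X_i]\text{ is }\delta_{ij}\,\sigma(u_j).$$

The image of $\lambda(\sigma,\tau)$ lies in $L_d(\Phi)$. By the last formula, the coefficient of $X_3X_1X_3X_2X_1^{d-4}$ in this image is $\sigma(u_1)\tau(u_2)$. Extend this coefficient functional continuously to $L_d(\Gamma)$, and pull it back to $\psi\in L_d(G_F)^*$. Since $u_1=u_2/x$,
$$\Theta(\psi)=\omega\bigl((u_1)\otimes(u_2)\bigr)=-\frac{d\bar x\wedge d\bar y}{\bar x(\bar y-\bar z_3)}\ne0.$$

**Step 5: function fields.** Let $F$ be finite over $k(t_1,\dots,t_r)$, with $\operatorname{char}k=0$ and $r\ge2$. Extend the $p$-adic valuation to $k$, take the Gauss extension to $k(t_1,\dots,t_r)$, and extend that to $F$. The residue field $E$ is finite over a rational function field in $r$ variables. The degree of imperfection is invariant under finite extensions, so $[E:E^p]\ge p^2$. ∎

## 5. Relations among Steinberg relations, and the case $n=4$

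In this section $p$ is odd. We use the notation $V,R,P$ for any field. Since $(-1)=0$, signs can be ignored in $V$.

The plan is to turn an element of $\ker\delta$ into a $4$-cycle of $GL_3(F)$. An explicit cochain recovers the element, modulo $P$, from the cycle. This cochain vanishes on monomial matrices, and the norm residue theorem shows that every $4$-cycle is stably homologous to a monomial one.

### 5.1. Leading coefficients

For a lexicographic order on the variables, let $\operatorname{lc}:K(t_1,\dots,t_k)^\times\to K^\times$ be the leading coefficient homomorphism.

If $u$ and $1-u$ both have leading monomial $1$, then $\operatorname{lc}(1-u)=1-\operatorname{lc}u$. Otherwise one of $u$, $1-u$, $u/(u-1)$ has leading coefficient $1$, so $\operatorname{lc}r(u)=0$. This gives two facts:

- $\operatorname{lc}$ preserves $R$ and $P$;
- $\operatorname{lc}r(u)$ is unchanged when the variables are multiplied by nonzero constants.

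The next lemma is an elementary case of homotopy invariance for polylogarithmic complexes; compare [Ru].

**Lemma 5.1.** *Let $W\subseteq V(K(t))$ be spanned by $V(K)$ and the classes $e_a=(t-a)$, $a\in K$. Put $R_W=R(K(t))\cap\Lambda^2W$. If $\xi\in R_W\otimes W$ and $\delta\xi=0$, then $\xi-\operatorname{lc}\xi\in P(K(t))$.*

*Proof.* Write $W=V(K)\oplus\bar W$, where $\bar W$ has basis $(e_a)$. Choose a total order on $K$, and put $r_{ab}=r\bigl((t-a)/(b-a)\bigr)$. Then
$$R_W=R(K)\oplus\bigoplus_{a<b}\mathbb F_p\,r_{ab}.$$
Indeed, $r_{ab}$ projects to $e_a\wedge e_b\in\Lambda^2\bar W$. An element of $R_W$ with zero projection has the form $\sum e_a\wedge c_a+\eta$, with $c_a\in V(K)$ and $\eta\in\Lambda^2V(K)$. Tame symbols give $c_a=0$, and applying $\operatorname{lc}$ gives $\eta\in R(K)$.

The kernel of $\Lambda^2\bar W\otimes\bar W\to\Lambda^3\bar W$ is spanned by the elements
$$(e_a\wedge e_b)\otimes e_a\qquad\text{and}\qquad(e_b\wedge e_c)\otimes e_a-(e_a\wedge e_b)\otimes e_c,$$
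with $a,b,c$ distinct. The first is the projection of $r(u)\otimes(u)$ for $u=(t-a)/(b-a)$. Modulo elements of the first kind, the second is the projection of $r(u)\otimes(u)$ for the Möbius function $u$ sending $a,b,c$ to $0,1,\infty$.

Since $\operatorname{lc}$ preserves $P$, we may subtract such elements from $\xi$. So assume that
$$\xi=\sum_{a<b}r_{ab}\otimes y_{ab}+\sum_a\eta_a\otimes e_a+\xi_0,$$
with $y_{ab}\in V(K)$, $\eta_a\in R(K)$ and $\xi_0\in R(K)\otimes V(K)$. The component of $\delta\xi$ of degree two in $\bar W$ gives $y_{ab}=0$. The component of degree one then gives $\eta_a=0$. Thus $\xi=\xi_0=\operatorname{lc}\xi$. ∎

### 5.2. A cochain on $GL_N$

We use the bar complex with $\mathbb F_p$-coefficients. Its $k$-chains are spanned by tuples $(g_0,\dots,g_k)$ modulo left translation. Such a tuple is also written $[h_1|\cdots|h_k]$, where $h_j=g_{j-1}^{-1}g_j$. A chain is *monomial* if it comes from the group $M_N$ of monomial matrices. For diagonal $h$, let $h^\nu\in V$ be the class of its $\nu$-th entry.

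**Proposition 5.2.** *For $N\ge3$ there are a $3$-cochain $\phi_3$ on $GL_N(F)$ with values in $\Lambda^3V$, and a $4$-cochain $\phi_4$ with values in $R\otimes V$. They are compatible with field extensions, and:*

1. *$\delta\phi_4=\phi_3\partial$.*
2. *$\phi_4\partial$ takes values in $P$.*
3. *$\phi_4$ vanishes on monomial chains.*
4. *For diagonal matrices, $\phi_3[h_1|h_2|h_3]=-\sum_{\nu_1<\nu_2<\nu_3}h_1^{\nu_1}\wedge h_2^{\nu_2}\wedge h_3^{\nu_3}$.*
5. *Let $g_j\in GL_N(F)$, and let $t_j(y)$ be diagonal matrices whose entries are fixed integer powers of $y$. There are $\theta\in R(F)\otimes V(F)$ and $r\in R(F)$ such that*
$$\phi_4\bigl(g_0t_0(y),\dots,g_4t_4(y)\bigr)=\theta+r\otimes(y)$$
*for every $y\ne0$ in every extension of $F$.*

The construction adapts Goncharov's explicit third Chern class [Go93, Go95]. We give a version without denominators and prove the identities we need.

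*Proof.* For $d_0,\dots,d_q$ in an abelian group, put
$$\langle d_0,\dots,d_q\rangle=(d_1-d_0)\wedge\dots\wedge(d_q-d_{q-1})=\sum_i(-1)^i\,d_0\wedge\dots\wedge\widehat{d_i}\wedge\dots\wedge d_q.$$

*An identity.* Let $D_{ij}=D_{ji}$ be free generators indexed by the edges of the complete graph on $\{0,\dots,4\}$. For a vertex $m$ with complement $i<j<k<l$, put
$$A_m=D_{ij}+D_{kl},\qquad B_m=D_{ik}+D_{jl},\qquad C_m=D_{il}+D_{jk}.$$
Then
$$\sum_i(-1)^i\langle D_{ij}\rangle_{j\ne i}=-\sum_m(-1)^mA_m\wedge B_m\wedge C_m.\tag{5.1}$$

To see this, note that both sides transform under $\Sigma_5$ by the sign character. They involve only triples of edges forming a star or a triangle. A triangle has coefficient zero, because transposing the other two vertices fixes its monomial. The stars form one orbit, and $D_{01}\wedge D_{02}\wedge D_{03}$ has coefficient $-1$ on both sides.

Contracting (5.1) with the functional $D_{ij}\mapsto1$ and dividing by $2$ gives
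$$\sum_m(-1)^m\langle A_m,B_m,C_m\rangle=0.\tag{5.2}$$

*Generic matrices.* Consider $N\times N$ matrices $H_0,\dots,H_k$ whose entries are algebraically independent over $F$. Let $a\in\mathbb Z_{\ge0}^{k+1}$ have sum $|a|=N$. Let $\Delta_a$ be the class of the determinant formed by the first $a_0$ columns of $H_0$, then the first $a_1$ columns of $H_1$, and so on.

Write $\varepsilon_i$ for the unit vectors and $\mathbf 1$ for their sum. Define
$$f_3(H_0,\dots,H_3)=\sum_{|b|=N-3}\langle\Delta_{b+\mathbf 1-\varepsilon_0},\dots,\Delta_{b+\mathbf 1-\varepsilon_3}\rangle,$$
$$f_4(H_0,\dots,H_4)=-\sum_{|b|=N-3}\ \sum_m(-1)^m\langle A_m,B_m,C_m\rangle\otimes A_m.$$
Here $b$ has nonnegative entries, and in the second formula $D_{ij}=\Delta_{b+\mathbf 1-\varepsilon_i-\varepsilon_j}$.

The classes $A_m,B_m,C_m$ are those of the three terms of a three-term Plücker relation. Hence $\langle A_m,B_m,C_m\rangle=r(u)$ for some $u$, and $f_4$ has values in $R\otimes V$.

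Left translation by $GL_N(F)$ adds the same class to all the $\Delta_a$. So $f_3$ is invariant, and $f_4$ is invariant by (5.2).

By (5.1),
$$\delta f_4=\sum_b\sum_i(-1)^i\langle D_{ij}\rangle_{j\ne i}.$$
The terms with $b_i=0$ add up to $f_3\partial$. In the remaining terms write $b=c+\varepsilon_i$. For fixed $c$, they add up to $\sum_i(-1)^i\langle\Delta_{c+\mathbf 1-\varepsilon_j}\rangle_{j\ne i}=0$. Thus $\delta f_4=f_3\partial$.

It follows that $\xi=f_4\partial(H_0,\dots,H_5)$ lies in $\ker\delta$. It is built from classes of polynomials that have coefficients $\pm1$ and degree at most one in each variable. Taking the leading coefficient in one variable preserves this property. Applying Lemma 5.1 to one variable at a time, we find that $\xi$ is congruent modulo $P$ to an element built from the classes $(\pm1)=0$. So $\xi\in P$.

*Arbitrary matrices.* Let $Y_0,Y_1,\dots$ be matrices of indeterminates. Order the variables first by matrix, then by column, then by row, with earlier variables dominant. Put
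$$\phi_k(g_0,\dots,g_k)=\operatorname{lc}f_k(g_0Y_0,\dots,g_kY_k).$$
The value is unchanged if $Y_0,\dots,Y_k$ are replaced by any increasing subsequence of the $Y_j$. So (1) and (2) follow from the generic identities.

Replacing $g_j$ by $g_jt_j$, with $t_j$ diagonal, rescales the variables. By §5.1 this does not change $\operatorname{lc}\langle A_m,B_m,C_m\rangle$. In the situation of (5), it changes $\operatorname{lc}A_m$ by a fixed multiple of $(y)$. This proves (5).

For permutation matrices, every $\operatorname{lc}\Delta_a$ is $(\pm1)=0$. By the rescaling invariance, $\operatorname{lc}\langle A_m,B_m,C_m\rangle=0$ for all monomial matrices. This proves (3).

For diagonal $g_j$, the leading term of each determinant is the product along its main diagonal. So $\operatorname{lc}\Delta_a$ is the class of the product of the first $a_0$ entries of $g_0$, the next $a_1$ entries of $g_1$, and so on. Hence
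$$\operatorname{lc}\Delta_{b+\mathbf 1-\varepsilon_j}-\operatorname{lc}\Delta_{b+\mathbf 1-\varepsilon_{j-1}}=-h_j^{\nu_j},\qquad\nu_j=b_0+\dots+b_{j-1}+j.$$
As $b$ varies, $(\nu_1,\nu_2,\nu_3)$ runs once through all increasing triples. This proves (4). ∎

### 5.3. Monomial cycles

**Lemma 5.3.** *The map $H_4(M_\infty,\mathbb F_p)\to H_4(GL_\infty(F),\mathbb F_p)$ is surjective.*

*Proof.* We use two known results.

First, by the Barratt–Priddy–Quillen–Segal theorem, $BM_\infty^+$ is the base component of $\Omega^\infty\Sigma^\infty(BF^\times_+)$. The map $BM_\infty^+\to BGL(F)^+$ is induced by the natural map of ring spectra $\Sigma^\infty(BF^\times_+)\to K(F)$; see [We, IV.4].

Second, since $\zeta\in F$, the groups $K_*(F;\mathbb Z/p)$ are spanned by products of units and the Bott element. Indeed, by the Rost–Voevodsky norm residue theorem, the mod $p$ motivic cohomology ring of $F$ is $(K^M_*(F)/p)[\tau]$, with $\tau\in H^0(F,\mathbb Z/p(1))$. The motivic spectral sequence is multiplicative, and these generators are represented by the units and the Bott element. See [We, VI.4].

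The units and the Bott element come from $BF^\times$. So $BM_\infty^+\to BGL(F)^+$ is surjective on homotopy with $\mathbb Z/p$-coefficients. The image of $H_*(M_\infty,\mathbb F_p)$ is therefore a Pontryagin subring containing $H_*(F^\times,\mathbb F_p)$ and all mod $p$ Hurewicz images.

The product map $BF^\times\times BSL(F)^+\to BGL(F)^+$ is an equivalence. Localize the infinite loop space $BSL(F)^+$ at $p$. Stable $k$-invariants of degrees $2$ and $3$ vanish at odd primes. So its fourth Postnikov truncation is, as an infinite loop space,
$$K(\pi_2,2)\times K(\pi_3,3)\times K(\pi_4,4).$$
In degrees $1$ to $4$, the mod $p$ homology of this product is spanned by mod $p$ Hurewicz images and by products of two classes of degree $2$. The lemma follows. ∎

### 5.4. Proof of Theorem C

Clearly $\delta P=0$. If $F$ is finite, then $\Lambda^2V=0$. So assume $F$ is infinite.

Write $\times$ for the shuffle product of chains on commuting subgroups. Put
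$$h(a)=\operatorname{diag}(a,a^{-1},1),\qquad c(y)=\operatorname{diag}(y,y,y^{-2}),$$
$$Z(a,b,y)=[h(a)]\times[h(b)]\times[c(y)].$$
Torus cycles of this kind are familiar from the work of Suslin and Mirzaii on $H_3(GL_n)$.

By Proposition 5.2(4), $\phi_3(Z(a,b,y))$ is minus the sum of $h(a)^i\wedge h(b)^j\wedge c(y)^k$ over pairwise distinct $i,j,k$. So, for every $N\ge3$,
$$\phi_3(Z(a,b,y))=-4\,(a)\wedge(b)\wedge(y).\tag{5.3}$$

Let $\gamma_{ijk}\in H_3(M_3,\mathbb F_p)$ be the product of the three $1$-cycles that place $a,b,y$ in diagonal positions $i,j,k$, respectively. Conjugation by permutation matrices shows that $\gamma_{ijk}$ depends only on which indices coincide. Expanding, we get
$$[Z(a,b,y)]=2\gamma_{111}-2(\gamma_{112}+\gamma_{121}+\gamma_{211})+4\gamma_{123}.$$
Each of the three summands is trilinear and antisymmetric in $(a,b,y)$. Hence $[Z(a,b,y)]$ factors through a linear map $\Lambda^3V\to H_3(M_3,\mathbb F_p)$.

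The cycle $[h(a)]\times[h(b)]$ represents $\{a,b\}^{\pm2}$ in $H_2(SL(F),\mathbb Z)=K_2(F)$ [Mi, §8]. For infinite $F$, the map $H_2(GL_2(F),\mathbb Z)\to H_2(GL(F),\mathbb Z)$ is an isomorphism [Su]. So for $x\ne0,1$ there is a $3$-chain $w_x$ on $GL_2(F)$ with
$$\partial w_x=[h(x)]\times[h(1-x)].$$
Since $c(y)$ commutes with $GL_2$, the chain $w_x\times[c(y)]$ is defined. Its boundary is $Z(x,1-x,y)$.

We claim that, for every $N\ge3$,
$$\phi_4\bigl(w_x\times[c(y)]\bigr)\equiv-4\,r(x)\otimes(y)\pmod P.\tag{5.4}$$
The chain is a combination of tuples $(g_0,\dots,g_j,g_jc(y),\dots,g_3c(y))$. By Proposition 5.2(5), the left side equals $\theta+r\otimes(y)$, with $\theta$ and $r$ independent of $y$.

Take $y=1$. Since $[1]=\partial[1|1]$, the chain $w_x\times[1]$ is a boundary plus a monomial chain. So $\theta\in P$.

Now take $y$ transcendental over $F$ and apply $\delta$. By (5.3), $r\wedge(y)=-4\,r(x)\wedge(y)$. Hence $r=-4\,r(x)$, which proves (5.4).

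Finally, let $\xi=\sum_ir(x_i)\otimes(y_i)$ lie in $\ker\delta$, and put $w=\sum_iw_{x_i}\times[c(y_i)]$. Since $[Z]$ factors through $\Lambda^3V$, the cycle $\partial w$ bounds a monomial chain $w'$. By Lemma 5.3, for some $N$ the cycle $w-w'$ is a boundary plus a monomial chain in $GL_N(F)$.

Proposition 5.2(2) and (3) now give $\phi_4(w)\in P$. By (5.4), $-4\xi\in P$. Since $p$ is odd, $\xi\in P$. ∎

### 5.5. Proof of Theorem B(1)

Let $G=G_F$. Since $p$ is odd, $L_2$ is topologically spanned by commutators, so $L_2^*\subseteq\Lambda^2V$. By the known property $\mathrm{KU}_3$ and Lemma 3.1, $L_2^*$ is spanned by elements $a\wedge b$ with $a\cup b=0$. By Merkurjev–Suslin, $L_2^*\subseteq R$.

For $\psi\in L_3^*$, the form $(\ell,\sigma)\mapsto\psi([\ell,\sigma])$ on $L_2\times L_1$ defines $\xi(\psi)\in R\otimes V$. The Jacobi identity says that $\delta\xi(\psi)=0$. So $\xi(\psi)\in P$ by Theorem C.

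If $\rho$ has type $(a,b,c)$, then
$$\xi(\psi_\rho)=(a\wedge b)\otimes c-(b\wedge c)\otimes a.$$
For the type $(u,u,1-u)$ of Lemma 3.2(a), this is $-r(u)\otimes(u)$. So after subtracting a combination of the $\psi_\rho$, we may assume that $\psi$ kills $[L_2,L_1]$.

If $p\ge5$, this gives $\psi=0$.

If $p=3$, then $L_3$ is topologically spanned by $[L_2,L_1]$ and the cubes. Cubing is additive modulo $[L_2,L_1]$, so $\psi(\sigma^3)=\sigma(a)$ for some $a\in F^\times$ and all $\sigma\in L_1$. Then $\psi=\psi_{\kappa_a}$ by Lemma 3.2(b).

In both cases the $\psi_\rho$ span $L_3^*$. Lemma 3.1 gives $\mathrm{KU}_4$. ∎

## 6. Local fields and finitely generated fields

### 6.1. Proof of Theorem D(1)

Let $G$ be a Demushkin group. Thus $V=H^1(G,\mathbb F_p)$ is finite, and the cup product $V\times V\to H^2(G,\mathbb F_p)\cong\mathbb F_p$ is nondegenerate. For a local field containing $\zeta$, the group $G_F(p)$ is Demushkin or trivial. By [MT15, §5] we may assume $\dim V\ge3$.

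Call $a_1\otimes\dots\otimes a_d\ne0$ a *string* if $a_i\cup a_{i+1}=0$ for all $i$.

*Every string is the type of a representation.* This is known from work of Mináč–Tân and Pál–Szabó, and we recall the argument. Construct the entries one diagonal at a time. The second diagonal exists by hypothesis. For $e\ge3$, adding characters $\chi_i$ to the entries $(i,i+e-1)$ changes the obstruction at $(i,i+e)$ by
$$a_i\cup\chi_{i+1}+\chi_i\cup a_{i+e-1}.$$
By nondegeneracy, we can choose $\chi_1=0,\chi_2,\chi_3,\dots$ successively so that all these obstructions vanish.

Let $J_d\subseteq V^{\otimes d}$ be the common kernel of the contractions of adjacent factors by the cup product. The dual of $I^d/I^{d+1}$ lies in $J_d$, and it surjects onto $L_d^*$. By Lemma 3.1 and induction, it suffices to show that strings span $J_d$.

For $b\in V$, let $\partial_b:J_d\to J_{d-1}$ be contraction of the last factor with $b$.

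*Claim 1. For every proper subspace $H\subset V$, the map $J_d\to\operatorname{Hom}(H,J_{d-1})$, $\xi\mapsto(b\mapsto\partial_b\xi)$, is onto.*

By nondegeneracy, a given homomorphism comes from some $\xi\in J_{d-1}\otimes V$. This settles $d=1$. For $d\ge2$, choose $c\ne0$ orthogonal to $H$. Adding $\eta\otimes c$ to $\xi$, with $\eta\in J_{d-1}$, does not change the homomorphism. It changes the last contraction of $\xi$ by $\partial_c\eta$, which by induction is an arbitrary element of $J_{d-2}$. So we can arrange $\xi\in J_d$.

*Claim 2. For every subspace $H\subseteq V$, the space $J_d\cap(V^{\otimes(d-1)}\otimes H)$ is spanned by strings ending in $H$.*

This is clear for $d=1$. Let $d\ge2$, and write an element as $\xi=\sum\xi_i\otimes b_i$, with $(b_i)$ a basis of $H$. For $i\ge2$, the plane spanned by $b_1,b_i$ is a proper subspace of $V$. So Claim 1 gives $\eta_i\in J_{d-1}$ with
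$$\partial_{b_i}\eta_i=\partial_{b_i}\xi_i=-\partial_{b_1}\eta_i.$$
Then
$$\xi=\sum_{i\ge2}\eta_i\otimes(b_1+b_i)+\sum_{i\ge2}(\xi_i-\eta_i)\otimes b_i+\Bigl(\xi_1-\sum_{i\ge2}\eta_i\Bigr)\otimes b_1.$$
Each term of the first two sums lies in $J_d$, and hence so does the last term. If $\eta\otimes b\in J_d$ and $b\ne0$, then $\eta\in J_{d-1}\cap(V^{\otimes(d-2)}\otimes b^\perp)$. Induction proves the claim.

Taking $H=V$ finishes the proof. ∎

### 6.2. Proof of Theorem D(2)

Choose a discrete valuation $v$ of $F$, with residue field $E$, and a nonzero character $\chi:E^\times\to\mathbb F_p$ with $\chi(-1)=0$. If $F$ is global, take a finite place not above $p$, split in $F(\sqrt{-1})$ when $p=2$. Otherwise take $E$ infinite and finitely generated, and let $\chi$ be a discrete valuation of $E$ modulo $p$.

Let $\varpi$ be a uniformizer, and $b$ a unit with $\chi(\bar b)=1$. Define $\sigma,\tau\in L_1(G_F)$ by
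$$\sigma(a)=v(a)\bmod p,\qquad\tau(a)=\chi\bigl(\overline{a\varpi^{-v(a)}}\bigr).$$
The tame symbol shows that
$$a\cup a'=0\ \Longrightarrow\ \sigma(a)\tau(a')=\sigma(a')\tau(a).\tag{6.1}$$

Put $d=n-1$. The Moore determinant in four variables is the product of all nonzero $\mathbb F_p$-linear forms, taken up to scalars. Its degree is $p^3+p^2+p+1\le d-2$. Let
$$f=\sum f_{ijkl}\,\alpha_1^i\beta_1^j\alpha_2^k\beta_2^l$$
be a nonzero homogeneous multiple of it of degree $d-2$. For $w_1,w_2\in L_1$ put
$$\lambda=\sum f_{ijkl}\bigl[(\operatorname{ad}\sigma)^i(\operatorname{ad}\tau)^jw_1,\ (\operatorname{ad}\sigma)^k(\operatorname{ad}\tau)^lw_2\bigr]\in L_d.$$

**Every representation kills $\lambda$.** Let $\rho$ have type $(a_i)$. By (6.1), consecutive vectors $(\sigma(a_i),\tau(a_i))\in\mathbb F_p^2$ are linearly dependent. Cutting at the zero vectors puts $\rho_*\sigma$ and $\rho_*\tau$ in block-diagonal form. On each block $B$, both are $\mathbb F_p$-multiples of a single matrix $N_B$.

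Expand $\rho_*\lambda$ in blocks. Fix three blocks $B_0,B_1,B_2$, and one of the two orders $(Z,Z')$ of $\rho_*w_1,\rho_*w_2$. The corresponding contribution is the image of a polynomial in $s_0,s_1,s_2$ under the linear map
$$s_0^is_1^js_2^k\mapsto N_{B_0}^i\,Z_{B_0B_1}\,N_{B_1}^j\,Z'_{B_1B_2}\,N_{B_2}^k.$$
That polynomial is $\pm f$ evaluated at four $\mathbb F_p$-linear forms in $s_0,s_1,s_2$. Four such forms are linearly dependent, so the polynomial is zero. Thus $\rho_*\lambda=0$.

**Suitable $w_1,w_2$ give $\lambda\ne0$.** By a *filtered module* we mean a finite $\mathbb F_p[G_F]$-module with a filtration $M=M^0\supseteq M^1\supseteq\dots\supseteq0$ whose graded pieces have trivial action. The Lie algebra $L(G_F)$ acts on $\operatorname{gr}M$, by the Leibniz rule on tensor products.

The field $F$ is Hilbertian, so every finite split embedding problem with abelian kernel has a surjective solution [FJ, §§13.4, 16.4]. Apply this to $M\rtimes\bar G\to\bar G$, where $\bar G$ is the image of $G_F$ in $\operatorname{Aut}M$.

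We obtain a filtered module $M^+=\mathbb F_pe\oplus M$, with $e$ in degree $0$ and the submodule $M$ shifted up by one. For any given $m\in\operatorname{gr}^0M$, surjectivity provides $w\in L_1$ with $we=m$ and $w\operatorname{gr}M=0$. By induction, for $\ell_1,\dots,\ell_r\in L(G_F)$, the element $[\ell_1,[\dots,[\ell_r,w]]]$ kills $\operatorname{gr}M$ and sends $e$ to $\ell_1\cdots\ell_rm$.

Take $M=\kappa_\varpi\otimes\kappa_b$, from Lemma 3.2(b). Then
$$\operatorname{gr}M=\mathbb F_p[\alpha,\beta]/(\alpha^{d+1},\beta^{d+1}),$$
and $\sigma,\tau$ act as multiplication by $\alpha,\beta$. Apply the construction to $(M,1)$, obtaining $e_1$ and $w_1$. Apply it again to $(M^+\otimes M,\ e_1\otimes1)$, obtaining $e_2$ and $w_2$. Then
$$\lambda e_2=\sum f_{ijkl}\,\bigl((\operatorname{ad}\sigma)^i(\operatorname{ad}\tau)^jw_1\bigr)\,\sigma^k\tau^l(e_1\otimes1)=\sum f_{ijkl}\,\alpha^i\beta^j\otimes\alpha^k\beta^l\ne0.$$

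So $\lambda$ is a nonzero element of $L_d$ killed by every $\psi_\rho$. By Lemma 3.1, $\mathrm{KU}_n$ fails. ∎

## References

- [Bo] V. Bolbachan, *On Goncharov's conjecture in next to Milnor degree*, arXiv:2404.06271.
- [Ef14] I. Efrat, *The Zassenhaus filtration, Massey products, and representations of profinite groups*, Adv. Math. 263 (2014), 389–411.
- [Ef21] I. Efrat, *The kernel generating condition and absolute Galois groups*, arXiv preprint, June 2021.
- [EM17] I. Efrat and J. Mináč, *Galois groups and cohomological functors*, Trans. Amer. Math. Soc. 369 (2017), 2697–2720.
- [FJ] M. Fried and M. Jarden, *Field Arithmetic*, 3rd ed., Springer, 2008.
- [Go93] A. Goncharov, *Explicit construction of characteristic classes*, Adv. Soviet Math. 16 (1993), 169–210.
- [Go95] A. Goncharov, *Geometry of configurations, polylogarithms, and motivic cohomology*, Adv. Math. 114 (1995), 197–318.
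- [KRS] A. Kupers, D. Rudenko and I. Sierra, *The Goncharov Lie coalgebra of a field*, arXiv:2606.23863.
- [Mi] J. Milnor, *Introduction to Algebraic K-Theory*, Princeton University Press, 1971.
- [MS96] J. Mináč and M. Spira, *Witt rings and Galois groups*, Ann. of Math. 144 (1996), 35–60.
- [MT15] J. Mináč and N. D. Tân, *The kernel unipotent conjecture and the vanishing of Massey products for odd rigid fields* (with an appendix by I. Efrat, J. Mináč and N. D. Tân), Adv. Math. 273 (2015), 242–270.
- [MT17] J. Mináč and N. D. Tân, *Triple Massey products and Galois theory*, J. Eur. Math. Soc. 19 (2017), 255–284.
- [MTT] J. Mináč, N. D. Tân and N. T. Trà, *Zassenhaus filtrations as intersections*, arXiv:2510.20133.
- [Ru] D. Rudenko, *The strong Suslin reciprocity law*, Compos. Math. 157 (2021), 649–676.
- [Su] A. Suslin, *Homology of $GL_n$, characteristic classes and Milnor K-theory*, Lecture Notes in Math. 1046, Springer, 1984, 357–375.
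- [We] C. Weibel, *The K-book*, Amer. Math. Soc., 2013.
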